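\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}
\newcommand{\x}{\mathbf x}
\newcommand{\Q}{\mathbf Q}
\newcommand{\V}{\mathbf V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
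\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H^1}
\newcommand{\cri}{\mathrm{cr}}
\newcommand{\cav}{\mathrm{cav}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[2]{\smallskip\noindent #1. \textit{#2}:}

\begin{document}

\title[Regularity and uniqueness for the Morawetz problem]{Regularity and uniqueness of entropy solutions\\ of the Morawetz problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entropy solutions of the two-dimensional steady potential flow equations for a polytropic gas with any adiabatic exponent $\gamma>1$. The solutions are only assumed to be bounded, and they may change type, contain strong shocks, and cavitate. Away from stagnation, where the velocity lies locally in a half-plane, we prove that the subsonic region is open and that the flow is analytic in it. Up to a set of zero length, this region ends either at a rectifiable set of compressive shocks or at points where the flow is at least sonic on average. The velocity has strong traces on all Lipschitz curves, including the obstacle. We then show that the entropy condition implies a minimum principle for the velocity potential, and deduce a uniqueness theorem: whenever a subsonic flow past a smooth profile exists, it is the only entropy solution with the same data. The proofs rest on three constructions of entropies and on Liouville theorems that hold across the sonic line and up to the vacuum.
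\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the Morawetz problem one seeks a steady, plane, irrotational flow of a polytropic gas past an obstacle. The velocity $\bu$ and the density $\varrho$ satisfy
\begin{equation}\label{eq:sys}
\div(\varrho\bu)=0,\qquad \curl\bu=0,\qquad
\varrho=\Big(1-\frac{\gamma-1}{2}q^2\Big)^{\frac1{\gamma-1}},
\end{equation}
where $q=|\bu|$ and $\gamma>1$. Locally $\bu=\nabla\varphi$. The sound speed and the Mach number are $c=\varrho^{(\gamma-1)/2}$ and $M=q/c$. The system is elliptic for $q<q_\cri=\sqrt{2/(\gamma+1)}$ and hyperbolic for $q_\cri<q<q_\cav=\sqrt{2/(\gamma-1)}$. At $q=q_\cav$ the density vanishes.

Shiffman \cite{Sh} and Bers \cite{Be} constructed a smooth subsonic flow past a given profile for every free-stream speed below a critical value. For its uniqueness among smooth flows, see \cite{Be} and Finn--Gilbarg \cite{FG}. Above the critical value, smooth flows are exceptional \cite{Mo56}. Morawetz \cite{Mo85,Mo95} therefore proposed to construct weak solutions by vanishing viscosity and compensated compactness, assuming that the flow angle is bounded and that stagnation and cavitation are absent. Chen--Slemrod--Wang \cite{CSW} removed the assumption on cavitation for $\gamma<3$. Chen--Giron--Schulz \cite{CGS} admitted cavitation and proved existence for $\gamma=3$ and a supersonic free stream.

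This program produces velocity fields that are merely bounded and measurable, and it leaves two basic questions open.
\begin{enumerate}
\item[(a)] Does an entropy solution look like a transonic flow? The definition does not visibly prevent shocks and supersonic islands from being dense in the subsonic region. It does not even give the velocity a value on the obstacle.
\item[(b)] Is the weak theory consistent with the classical one? Below the critical speed there might be a second solution with the same data, containing a supersonic pocket, a shock, or a cavity.
\end{enumerate}
We address both questions for all $\gamma>1$, with no smallness or $BV$ assumption. Theorem \ref{thm:structure} describes the subsonic region and its boundary, and provides strong traces. Theorem \ref{thm:unique} answers (b) in the whole subcritical range. The link between them is a minimum principle, Theorem \ref{thm:min}: an entropy solution is analytic near any point at which its potential is touched from below with a subsonic slope. To our knowledge, these are the first regularity and uniqueness theorems for bounded entropy solutions of \eqref{eq:sys} that change type.

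The closest regularity results concern hyperbolic equations. For scalar conservation laws, strong traces are due to Vasseur \cite{Va}, and the structure of entropy solutions to De Lellis--Otto--Westdickenberg \cite{DOW1}. Golding \cite{Go} obtained trace results for isentropic gas dynamics with $\gamma=3$. For strictly hyperbolic, genuinely nonlinear $2\times2$ systems, Ancona--Marconi--Talamini \cite{AMT} proved a Liouville theorem and the vanishing of the mean oscillation outside the jump set, and Talamini \cite{Ta} proved strong traces. These works use kinetic entropies, which vanish on one side of a characteristic. For \eqref{eq:sys}, unique continuation rules out such entropies across the elliptic region, and strict hyperbolicity also fails at the sonic line and at the vacuum.

We take from \cite{Va,DOW1,AMT,Ta} the scheme of reducing regularity to Liouville theorems by blow-up. Several other ingredients have known origins. High-frequency separated entropies go back to DiPerna \cite{Di} and Morawetz \cite{Mo85,Mo95}. The sign arguments of \S\ref{sec:super} are in the spirit of Agmon--Nirenberg--Protter \cite{ANP}. The excess-decay argument of \S\ref{sec:compact} follows the pattern of Evans \cite{Ev}. The idea that an entropy inequality restricts touching by test functions appears, for the Burgers equation, in \cite{DOW2}.

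In \S\ref{sec:main} we define entropy solutions and state the main theorems. Section \ref{sec:entropy} collects basic facts on entropies. In \S\ref{sec:sub} and \S\ref{sec:super} we construct the entropies adapted to subsonic and to supersonic states. Compactness and $\varepsilon$-regularity are proved in \S\ref{sec:compact}, the Liouville theorems and the structure theorem in \S\ref{sec:liouville}, the minimum principle in \S\ref{sec:min}, and uniqueness in \S\ref{sec:unique}.

\smallskip
We write $\ba^\perp=(-a_2,a_1)$ and $\ba\wedge\bb=a_1b_2-a_2b_1$. The one-dimensional Hausdorff measure is $\cH$, and $B_r(\x)$ is a disc, centered at $0$ if $\x$ is omitted. The \emph{range} of a function is its essential range, and \emph{entire} means defined on $\R^2$. The letters $C$ and $\delta$ denote positive constants that may change from line to line.

\section{The Morawetz Problem and Main Theorems}\label{sec:main}

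\subsection{Problem setup}
Fix a unit vector $\e$ and $q_*>0$, and set
\[
K=\{\bu:\ |\bu|\le q_\cav,\ \bu\cdot\e\ge q_*\},\qquad K_+=K\cap\{q\ge q_\cri\}.
\]
The angle $\vartheta\in(-\frac\pi2,\frac\pi2)$ is measured from $\e$. Define
\[
\sigma=\int_{q_\cri}^q\frac{\varrho}{q}\,dq,\qquad \Lambda=\frac{M^2-1}{\varrho^2},\qquad
N=\int_{q_\cri}^q\frac{dq}{\varrho q},\qquad P=\frac1\varrho-N.
\]
The sonic line is $\sigma=0$, and the vacuum is $\sigma=\sigma_\cav<\infty$. Primes denote derivatives in $\sigma$ when applied to functions of the speed. We have $P'=\Lambda$ and $d\Lambda/dq=(\gamma+1)M^4/(q\varrho^2)>0$. At the vacuum, $\varrho N\to0$ and $\varrho P\to1$.

Each solution $H$ of Chaplygin's equation generates an entropy field by the Loewner--Morawetz relations:
\begin{equation}\label{eq:gen}
H_{\sigma\sigma}=\Lambda H_{\vartheta\vartheta},\qquad \Q_H(\bu)=H_\vartheta\,\bu^\perp-\varrho H_\sigma\,\bu .
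\end{equation}
The variable $\nu$ of \cite{CGS} is $\sigma_\cav-\sigma$. The generators $\vartheta$ and $\sigma$ give $\bu^\perp$ and $-\varrho\bu$. The special generator $H^*=\frac12\vartheta^2+\int_0^\sigma P$ gives
\[
\Q_*=\vartheta\,\bu^\perp-\bu+\varrho N\bu .
\]
Let $\cG$ be the real span of $\vartheta$, $\vartheta\sigma$, $H^*$, and the real and imaginary parts of all separated solutions $F(\sigma)e^{\lambda\vartheta}$ with $\lambda\in\mathbb C$. This space is invariant under translation and reflection of $\vartheta$. By Lemma \ref{lem:ode} below, $\Q_H$ is continuous on $K$ for $H\in\cG$.

\begin{definition}[Entropy Solutions]\label{def:sol}
A measurable field $\bu:D\to K$ on an open set $D$ is an \emph{entropy solution} if it solves \eqref{eq:sys} in distributions, $\mu:=\div\Q_*(\bu)$ is a nonnegative measure, and for every $H\in\cG$ there is a constant $C_H$ with
\begin{equation}\label{eq:dom}
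|\div\Q_H(\bu)|\le C_H\,\mu .
\end{equation}
We write $\cE(D)$ for the class of such solutions with $K$ and the constants $C_H$ fixed.
\end{definition}

\begin{remark}
Condition \eqref{eq:dom} says that the entropy inequality holds for $H^*+\varepsilon H$ whenever $|\varepsilon|$ is small. It is thus a consequence of the entropy inequalities for all convex generators in the setting of \cite{CGS}; see Step 3 in \S7 of that paper. The solutions constructed there take values in a set $K$, so Theorem \ref{thm:structure} applies to them.

The condition $\bu\cdot\e\ge q_*$ is a local form of Morawetz's bounds on the speed and the angle. Some restriction on the branch of $\vartheta$ is unavoidable. Adding a multiple of $2\pi$ to $\vartheta$ on one side of an oblique expansion shock can give $\div\Q_*$ either sign.
\end{remark}

For the boundary value problem, let $\Omega$ be either the exterior of a smooth simple closed curve, or the region above a smooth simple curve that coincides with the $x_1$-axis outside a disc. Let $\n$ be the normal pointing into $\Omega$, and let $\bu_\infty=(q_\infty,0)$.

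\begin{definition}[Flows past an Obstacle]\label{def:bvp}
A field $\bu\in L^\infty(\Omega)$ is an \emph{entropy solution of the Morawetz problem} if, for some finite set $E\subset\overline\Omega$, the following hold:
\begin{enumerate}
\item[(i)] Each $\x\in\overline\Omega\setminus E$ is the center of a disc $B$ such that $\bu$ is an entropy solution in $B\cap\Omega$ for some $\e$ and $q_*$. If $\x\in\partial\Omega$, then $\e$ is tangent to $\partial\Omega$ at $\x$.
\item[(ii)] The trace of $\bu$, which exists by Theorem \ref{thm:structure}, satisfies $\bu\cdot\n=0$ a.e.\ on $\partial\Omega$.
\item[(iii)] The density does not vanish identically near any point of $E$.
\item[(iv)] $\bu(\x)\to\bu_\infty$ as $|\x|\to\infty$, after modification on a null set.
\end{enumerate}
\end{definition}

The set $E$ accommodates stagnation points. Since $\bu$ is bounded, the equations \eqref{eq:sys} hold across $E$.

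\subsection{Main theorems}
For an entropy solution $\bu$, let $\cS=\cS(\bu)$ be the open set of points near which $\bu$ agrees a.e.\ with a real analytic subsonic field. Let
\[
\cJ=\Big\{\x:\ \limsup_{r\to0}r^{-1}\mu(B_r(\x))>0\Big\}.
\]
By standard density estimates, $\cJ$ has $\sigma$-finite length, and its $\mu$-null subsets are $\cH$-null.

\begin{theorem}[Regularity and Transonic Shocks]\label{thm:structure}
Let $\gamma>1$, and let $\bu$ be an entropy solution in $D$.
\begin{enumerate}
\item[(i)] If $\liminf_{r\to0}\fint_{B_r(\x)}|\bu-\bu_0|=0$ for a subsonic state $\bu_0$, then $\x\in\cS$. In particular, $\{q<q_\cri\}$ coincides with $\cS$ up to a null set.
\item[(ii)] There is a countably rectifiable set $\Sigma\subset D$ with the following properties. At each $\x\in\Sigma$, the rescalings $\bu(\x+r\,\cdot)$ converge in $L^1_\loc$ to a planar shock. It has a subsonic state $\bu^+$ on $\{\mathbf y\cdot\n>0\}$, a supersonic state $\bu^-$ on the other side, and $\bu^-\cdot\n>\bu^+\cdot\n\ge0$. At $\cH$-a.e.\ $\x\in D\setminus(\cS\cup\Sigma)$,
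\[
\lim_{r\to0}\fint_{B_r(\x)}(q_\cri-q)_+=0 .
\]
\item[(iii)] The mean oscillation of $\bu$ on $B_r(\x)$ tends to zero for every $\x\in D\setminus\cJ$.
\item[(iv)] If $D'\subset D$ is a Lipschitz domain, then $\bu$ has a strong trace on $\partial D'$: for $\cH$-a.e.\ $\x\in\partial D'$ there is $\bu_0\in K$ with $\fint_{B_r(\x)\cap D'}|\bu-\bu_0|\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Minimum Principle]\label{thm:min}
Let $\bu=\nabla\varphi$ be an entropy solution in $D$, and let $\Phi\in C^1$. If $\varphi-\Phi$ has a local minimum at $\x$ and $|\nabla\Phi(\x)|<q_\cri$, then $\x\in\cS$.
\end{theorem}

There is no corresponding statement for maxima, because $\varphi$ has a concave kink along a transonic shock. In the plane, the one-sided principle is enough for uniqueness.

\begin{theorem}[Uniqueness below the Critical Speed]\label{thm:unique}
Let $\gamma>1$ and $0<q_\infty<q_\cri$. Suppose that \eqref{eq:sys} has an everywhere subsonic solution $\bar\bu\in C^\infty(\overline\Omega)$ with $\bar\bu\cdot\n=0$ on $\partial\Omega$ and $\bar\bu\to\bu_\infty$ at infinity. Let $\bu$ be an entropy solution of the Morawetz problem with the same $\bu_\infty$ and, if $\Omega$ is an exterior domain, the same circulation. Then $\bu=\bar\bu$.
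\end{theorem}

Together with \cite{Sh,Be}, this shows that the Morawetz problem for a smooth profile has exactly one entropy solution at every subcritical speed. We make no claim about existence or uniqueness at supercritical speeds, or about the rectifiability of shocks between two supersonic states.

\section{Entropy Structure}\label{sec:entropy}

For a generator $H$, put $\bv_H=(H_\vartheta,\varrho H_\sigma)$. Then
\begin{equation}\label{eq:wedge}
\Q_H\wedge\Q_G=q^2\,\bv_H\wedge\bv_G .
\end{equation}
Direct differentiation with respect to $\bu$ gives
\begin{equation}\label{eq:dQ}
d\Q_*=N\,d(\varrho\bu)+\vartheta\,d\bu^\perp .
\end{equation}
For $\sigma\ge0$, let $\kappa=\sqrt\Lambda$ and $k=\int_0^\sigma\kappa$. The value $k_\cav=k(\sigma_\cav)$ is finite. The Riemann invariants are $w=\vartheta+k$ and $z=\vartheta-k$.

\begin{lemma}[Separated Generators]\label{lem:ode}
Let $F''=\lambda^2\Lambda F$. Then $F$ and $\varrho F'$ extend continuously to the vacuum, where $\varrho F'=\lambda^2F$. Moreover,
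\begin{equation}\label{eq:poly}
\sup_{0\le\sigma\le\sigma_\cav}\big(|F|+|\varrho F'|\big)\le C(1+|\lambda|)^Ce^{C|\operatorname{Re}\lambda|}\big(|F(0)|+|F'(0)|\big).
\end{equation}
If $\lambda$ is real, the values of $|F|+|F'|$ at any two points of a fixed interval $[\sigma_*,0]$ differ by a factor of at most $C(1+|\lambda|)^C$.
\end{lemma}

\begin{proof}
Let $|\lambda|$ be large; bounded $\lambda$ needs only Gr\"onwall's inequality and the last argument below. On $|\sigma|\le|\lambda|^{-2/3}$ we have $|\Lambda|\le C|\sigma|$, so the size of $(F,|\lambda|^{-2/3}F')$ changes by a bounded factor.

Outside this interval, consider $I=|F'|^2+|\lambda|^2|\Lambda||F|^2$. For $\sigma>0$ it satisfies $|I'|\le(|\Lambda'/\Lambda|+2|\operatorname{Re}\lambda|\kappa)I$. For $\sigma<0$ and real $\lambda$, it satisfies $|I'|\le|\Lambda'/\Lambda|I$. This proves the subsonic estimate. It also proves \eqref{eq:poly} for $q\le q_\cav-|\lambda|^{-2}$, where $\Lambda$ is at most a power of $|\lambda|$.

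On the remaining interval, use $s=\log q$ and $G=\varrho F'-\lambda^2F$:
\[
F_s=G+\lambda^2F,\qquad G_s=-M^2G-\lambda^2\big(G+(1+\lambda^2)F\big).
\]
The term $-M^2G$ is a damping term, so $(F,|\lambda|^{-2}G)$ grows by a bounded factor. Since $M^2=-(\log\varrho)_s$ is not integrable, $G\to0$ at the vacuum.
\end{proof}

\begin{lemma}[Planar Jumps]\label{lem:jump}
Let $\bu^+\ne\bu^-$ be states in $K$ with $\bu^+-\bu^-$ parallel to a unit vector $\n$, and with equal values of $\varrho\bu\cdot\n$. Then $(\Q_*(\bu^+)-\Q_*(\bu^-))\cdot\n$ is nonzero, and has the sign of $(\bu^--\bu^+)\cdot\n$. If this sign is positive and $\bu^+$ is subsonic, then $\bu^-$ is supersonic and $\bu^+\cdot\n\ge0$.
\end{lemma}

\begin{proof}
Parametrize the line through $\bu^\pm$ by $t=\bu\cdot\n$, and let $j(t)=\varrho t$. Then $j$ is odd, and $dj/dt=\varrho(1-t^2/c^2)$. Thus, for $t>0$, the function $j$ increases until $t=c$ and then decreases to zero at the vacuum.

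Let $j_0=j(t^\pm)$. If $j_0\neq0$, then $t^+$ and $t^-$ have the same sign, and $|j|>|j_0|$ between them. In all cases, $(j-j_0)t>0$ a.e.\ between $t^-$ and $t^+$. By \eqref{eq:dQ} and an integration by parts,
\[
(\Q_*(\bu^+)-\Q_*(\bu^-))\cdot\n=\int_{t^-}^{t^+}N\,dj=-\int_{t^-}^{t^+}\frac{(j-j_0)\,t}{\varrho q^2}\,dt .
\]
At a vacuum endpoint, the boundary term vanishes because $j_0=0$ and $\varrho N\to0$. This proves the first claim. The second follows from the shape of $j$.
\end{proof}

We shall use two consequences. First, the potential of a nonconstant planar jump that is an entropy solution is concave and not affine. Second, a state in $K$ is determined by the numbers $\Q_H\cdot\n$, $H\in\cG$.

\section{Entropy Generators I: Subsonic States}\label{sec:sub}

For subsonic $\bu\neq0$, define $\V(\bu)=\bu^\perp-\mathrm i\sqrt{1-M^2}\,\bu$. Its real and imaginary parts are linearly independent.

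\begin{prop}[Peak Entropies]\label{prop:peak}
Let $R\subset K$ be a compact set that contains a subsonic state. Then there are a subsonic state $\zeta\in\partial R$ and entropy fields $\Q_j$, with generators in $\cG+\mathrm i\cG$, such that:
\begin{enumerate}
\item[(i)] Near $\zeta$ we have $\Q_j=g_j(\V+o(1))$ uniformly, where $g_j(\zeta)=1$ and the scalar functions $g_j$ are uniformly bounded on $R$.
\item[(ii)] For each $\varepsilon>0$, $|g_j|\ge\delta e^{-\varepsilon j}$ on some neighborhood of $\zeta$ independent of $j$.
\item[(iii)] For each neighborhood $U$ of $\zeta$, $\sup_{R\setminus U}|\Q_j|$ decays exponentially in $j$.
\end{enumerate}
In particular, $\Q_j\to\mathbf 1_{\{\zeta\}}\V(\zeta)$ boundedly and pointwise on $R$.
\end{prop}

\begin{proof}
Let $s(\sigma)=\int_\sigma^0\sqrt{-\Lambda}$ for $\sigma<0$, and $s=0$ for $\sigma\geq0$. Then $\max_Rs>0$. The convex function $\beta\mapsto\max_R(s+\beta\vartheta)$ is differentiable a.e. Choose a small $\beta$ at which it is differentiable. Then all maximizers of $h=s+\beta\vartheta$ on $R$ have the same $\vartheta$, and hence the same $s>0$. So the maximizer $\zeta$ is unique and subsonic, and it lies on $\partial R$.

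Fix $\sigma_1<0$ close to $0$, and put $\lambda=j(\beta+\mathrm i)$. For $\sigma<0$, the equation for $F$ reads $F''=j^2(1-\mathrm i\beta)^2|\Lambda|F$. Take the solution with $F(\sigma_1)=1$ and $F'(\sigma_1)=-j(1-\mathrm i\beta)|\Lambda(\sigma_1)|^{1/2}$. By the Liouville--Green approximation \cite[Chapter 10]{Ol}, uniformly on $K\cap\{\sigma\le\sigma_1\}$,
\[
F=\Big|\frac{\Lambda(\sigma_1)}{\Lambda}\Big|^{\frac14}e^{j(1-\mathrm i\beta)(s-s(\sigma_1))}\big(1+O(j^{-1})\big),\qquad
\frac{\varrho F'}{\lambda F}=\mathrm i\sqrt{1-M^2}+O(j^{-1}).
\]
For $\sigma\ge\sigma_1$, Gr\"onwall's inequality on $[\sigma_1,0]$ and \eqref{eq:poly} give
\[
|F|+|\varrho F'|\le Cj^Ce^{Cj(|\sigma_1|+|\beta|)}.
\]
Set $H_j=Fe^{\lambda\vartheta}$, $g_j=H_j/H_j(\zeta)$, and $\Q_j=\Q_{H_j}/(\lambda H_j(\zeta))$. On $\{\sigma\le\sigma_1\}$ we have $\Q_j=g_j(\V+O(j^{-1}))$, and $|g_j|$ is comparable to $e^{j(h-h(\zeta))}$. On $\{\sigma\ge\sigma_1\}$, both $g_j$ and $\Q_j$ are exponentially small, provided that $|\beta|$ and $|\sigma_1|$ are small compared with $\max_Rs$.
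\end{proof}

The next proposition replaces the monotonicity of $\bu\mapsto\varrho\bu$, which fails as soon as supersonic states are allowed.

\begin{prop}[A Coercive Pairing]\label{prop:coercive}
Let $\bu_0\in K$ be subsonic. There are entropy fields $\Q_i,\tilde\Q_i$, $i=1,2$, with generators in $\cG$, and a neighborhood $U$ of $\bu_0$, such that for all $\bu\in K$ and $\bar\bu\in U$,
\[
\Delta(\bu,\bar\bu):=\sum_{i=1}^2\big(\Q_i(\bu)-\Q_i(\bar\bu)\big)\wedge\big(\tilde\Q_i(\bu)-\tilde\Q_i(\bar\bu)\big)\ge\delta|\bu-\bar\bu|^2 .
\]
\end{prop}

\begin{proof}
Translate $\vartheta$ so that $\bu_0$ has coordinates $(\sigma_0,0)$. We work on a compact set of states slightly larger than $K$, which contains a neighborhood of $\bu_0$. The proof has three steps.

\step{1}{A pair for moderate speeds} The generators $H^*-P(\sigma_0)\sigma$ and $\vartheta(\sigma-\sigma_0)$ give fields that vanish at $\bu_0$. The wedge product of their vectors $\bv$ is
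\[
J_1=\varrho\big(\vartheta^2-(\sigma-\sigma_0)(P-P(\sigma_0))\big).
\]
Since $P$ is strictly decreasing for $\sigma<0$, we can fix $\sigma_1>0$ so that $J_1\ge\delta|\bu-\bu_0|^2$ for $\sigma\le2\sigma_1$. Also, $J_1$ is bounded up to the vacuum.

\step{2}{A pair for high speeds} For $\tau>0$, let $F$ and $G$ solve the equation of Lemma \ref{lem:ode} with $\lambda=\tau$, and with $(F,F',G,G')=(1,0,0,1)$ at $\sigma_0$. The generators $F\cosh\tau\vartheta$ and $G\sinh\tau\vartheta$ also give fields that vanish at $\bu_0$. Since $FG'-F'G=1$, the corresponding wedge product is
\[
J_2=\tau\varrho\,(\sinh^2\tau\vartheta+\Theta),\qquad \Theta=-F'G .
\]
Lemma \ref{lem:ode} gives
\begin{equation}\label{eq:Theta}
|\Theta|\le C\tau^C(\sigma-\sigma_0)^2\qquad\text{for }\sigma\le0 .
\end{equation}

The number of zeros of $G$ in $(\sigma_0,0)$ tends to infinity with $\tau$. By continuity of the Pr\"ufer angle, there are arbitrarily large $\tau$ with $G'(\sigma_1)=0$. Fix such a $\tau$. Changing the signs of both $F$ and $G$ if necessary, we may assume $G(\sigma_1)>0$. Then $G$ is positive and convex for $\sigma\ge0$, with its minimum at $\sigma_1$. Comparison with a hyperbolic cosine gives
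\[
\min\{G(0),G(2\sigma_1)\}\ge e^{\delta\tau}G(\sigma_1).
\]
Moreover $\Theta(\sigma_1)=1$, so $F'(\sigma_1)<0$.

If $F(\sigma_1)\ge0$, then $F'\le F'(\sigma_1)$ on $[0,\sigma_1]$. This would give $\Theta(0)\ge e^{\delta\tau}$, contrary to \eqref{eq:Theta}. Hence $F(\sigma_1)<0$. It follows that $F$ and $F'$ are negative and decreasing for $\sigma\ge\sigma_1$, so $\Theta\geq1$ there. For $\sigma\ge2\sigma_1$, the equation yields
\[
|F'(\sigma)|\ge|F'(\sigma_1)|\Big(1+\tau^2\sigma_1\big(P(\sigma)-P(2\sigma_1)\big)\Big).
\]
Since $\varrho P\to1$ at the vacuum, we obtain $\varrho\Theta\ge\delta e^{\delta\tau}$ for $\sigma\ge2\sigma_1$.

Finally, suppose that $\Theta(\sigma)<0$ at some $\sigma\in[0,\sigma_1]$. Then $F'(\sigma)>0$. Also $F(\sigma)<0$, since otherwise $F'$ would stay positive up to $\sigma_1$. Thus $F$ is concave on $[0,\sigma]$, so $F'(\sigma)\le F'(0)$ and $|\Theta(\sigma)|\le|\Theta(0)|$. In summary,
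\[
J_2\ge-C\tau^C(\sigma-\sigma_0)^2\quad\text{for }\sigma\le2\sigma_1,\qquad
J_2\ge\delta e^{\delta\tau}\quad\text{for }\sigma\ge2\sigma_1 .
\]

\step{3}{Conclusion} Fix a large exponent $m$, and then take $\tau$ large. We obtain $J_1+\tau^{-m}J_2\ge\delta|\bu-\bu_0|^2$ everywhere. By \eqref{eq:wedge}, this is the claim for $\bar\bu=\bu_0$. For $\bu$ and $\bar\bu$ near $\bu_0$, the function $\Delta$ is a quadratic form in $\bu-\bar\bu$ with continuous coefficients, and this form is positive definite at $(\bu_0,\bu_0)$. Elsewhere $\Delta$ is continuous. The estimate therefore persists for $\bar\bu$ near $\bu_0$.
\end{proof}

\section{Entropy Generators II: Supersonic States and Cavitation}\label{sec:super}

On the closed supersonic region, entropies with disjoint supports are available. We need two of them, together with a frame in which they point into different quadrants.

\begin{prop}[Separating Entropies]\label{prop:quad}
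Let $R\subset K_+$ be a compact set with more than one point. Possibly after the reflection $\vartheta\mapsto-\vartheta$, there are maps $\ba,\bb,\bc,\bd:R\to\R^2$ with the following properties. Each is a uniform limit of maps $\bv_H$ with $H\in\cG$. Neither $\ba$ nor $\bb$ vanishes identically. On $R$,
\begin{equation}\label{eq:quad}
\begin{gathered}
|\ba||\bb|=0,\qquad \bc\wedge\bd\ge\delta,\qquad d_2\ge\delta,\\
\min\{\ba\wedge\bd,\ \ba\wedge\bc\}\ge\delta|\ba|,\qquad \min\{\bb\wedge\bd,\ \bc\wedge\bb\}\ge\delta|\bb| .
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Let $\chi$ be a smooth convex function that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. We always take $\bd=(\vartheta-3,\varrho P)$, which is generated by $H^*-3\vartheta$. On $K_+$ it lies in the open second quadrant. The proof has five steps.

\step{1}{Vacuum states} Suppose that $R$ consists of vacuum states. For $\lambda>0$, the solution $F$ with $F(0)=1$ and $F'(0)=0$ is positive up to the vacuum. By Lemma \ref{lem:ode} and the density of exponentials, every map $(g(\vartheta),g'(\vartheta))$ with $g\in C^1$ is a uniform limit on $R$ of maps $\bv_H$.

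Choose $m_0<m_1<m_2$ strictly between two angles that occur in $R$. Let $\ba$, $\bb$, and $\bc$ correspond to
\[
g=-e^{-\tau\vartheta}\chi(m_0-\vartheta),\qquad g=e^{\tau\vartheta}\chi(\vartheta-m_2),\qquad g=\vartheta-m_1,
\]
respectively. In the first two cases $g'\ge\tau|g|$, so $\ba$ and $\bb$ point almost along $(0,1)$. Hence \eqref{eq:quad} holds for large $\tau$.

In all other cases, let $\bu_1$ be a state of minimal speed in $R$; it is not a vacuum state. Any other state $\bu_2\in R$ has $w(\bu_2)>w(\bu_1)$ or $z(\bu_2)<z(\bu_1)$. After a reflection if necessary, we may choose levels
\[
w(\bu_1)<m_0<m_1<m_2<w(\bu_2).
\]

\step{2}{Two sign principles} For $0<\sigma<\sigma_\cav$, put $X=H_\sigma+\kappa H_\vartheta$ and $Y=H_\sigma-\kappa H_\vartheta$. Then \eqref{eq:gen} becomes
\begin{equation}\label{eq:XY}
(\partial_\sigma-\kappa\partial_\vartheta)\frac X{\sqrt\kappa}=-\frac{\kappa'}{2\kappa}\frac Y{\sqrt\kappa},\qquad
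(\partial_\sigma+\kappa\partial_\vartheta)\frac Y{\sqrt\kappa}=-\frac{\kappa'}{2\kappa}\frac X{\sqrt\kappa}.
\end{equation}
Since $\kappa'>0$, Picard iteration shows that the condition $X\ge0\ge Y$ is preserved as $\sigma$ increases. Likewise, the condition $X,Y\ge0$ is preserved as $\sigma$ decreases. In both cases, $X/\sqrt\kappa$ is nondecreasing along the curves $w=\mathrm{const}$, in the direction of integration.

Prescribe smooth Cauchy data on a line $\sigma=\sigma_1$. By finite propagation speed, we may make the data periodic outside a large interval without changing the solution on $K_+$. We then solve by Fourier series. By \eqref{eq:poly}, the series for $\bv_H$ converges uniformly on $K_+$, and we may pass to the limit $\sigma_1\to0$.

For data $(H,H_\sigma)=(0,g)$, we may also pass to the limit $\sigma_1\to\sigma_\cav$. Indeed, the Fourier multiplier is $F_1(\sigma_1)F_2(\sigma)-F_2(\sigma_1)F_1(\sigma)$, where $F_1,F_2$ is the fundamental system at $\sigma=0$.

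Let $\mathsf U[f]$ be the solution with data $(f,0)$ on the sonic line. Let $\mathsf W[g]$ be the limiting solution with data $(0,g)$ at the vacuum. Both operators commute with $\partial_\vartheta$. The sign principles give:
\begin{itemize}
\item If $f'\ge0$, then $H=\mathsf U[f]$ satisfies $|H_\sigma|\le\kappa H_\vartheta$. Applied to a primitive, this shows that $\mathsf U$ preserves positivity.
\item If $g\ge0$, then $H=\mathsf W[g]$ satisfies $H_\sigma\ge\kappa|H_\vartheta|$ and $H\le0$.
\end{itemize}

\step{3}{The entropy $\ba$} Let $H=\mathsf W[g]$ with $g=\chi(m_0-k_\cav-\vartheta)$, and set $\ba=\bv_H$. Then $\ba=0$ for $w\ge m_0$. Since $g\ge0$, $g'\le0$, and $g''\ge0$, we have $H_\sigma\ge0$, $H_\vartheta\ge0$, and $H_{\vartheta\vartheta}\le0$. So $\ba$ lies in the closed first quadrant. Moreover, $H_\sigma$ is nonincreasing in $\sigma$, and $H_\sigma\ge g$.

On each curve $w=\mathrm{const}<m_0$, it follows that $X>0$ near the vacuum, and hence for all $\sigma>0$. Thus $H_\sigma\ge X/2>0$ there. By monotonicity in $\sigma$, also $H_\sigma>0$ at the sonic states with $w<m_0$. In particular, $\ba(\bu_1)\ne0$.

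\step{4}{Entropies close to the characteristic direction} For $\tau\ge1$ and a level $m$, let $H=\mathsf U[f]$ with $f'=e^{\tau\vartheta}\chi(\vartheta-m)$, and set $\bb_{\tau,m}=\bv_H$. This map vanishes for $w\le m$. The signs of the data give
\[
H_{\vartheta\vartheta}\ge\tau H_\vartheta\ge0,\qquad H_{\vartheta\vartheta\vartheta}\ge0 .
\]
Integrating \eqref{eq:gen} in $\sigma$, we find $H_\sigma\ge0$ and $H_{\vartheta\sigma}\ge0$.

We claim that $H_\vartheta>0$ on $\{w>m\}$. This is clear near the sonic line, where it gives $X>0$. Positivity of $X$ propagates along the curves $w=\mathrm{const}$, and $X\le2\kappa H_\vartheta$. At the vacuum, the claim follows from monotonicity in $\sigma$.

Let $\boldsymbol\ell=(1,\sqrt{M^2-1})/M$, with $\boldsymbol\ell=(0,1)$ at the vacuum. Away from the vacuum, $\bb_{\tau,m}\wedge\boldsymbol\ell=-\varrho Y/M$, and at the vacuum it equals $H_\vartheta$. By \eqref{eq:XY},
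\begin{equation}\label{eq:drift}
\bb_{\tau,m}\wedge\boldsymbol\ell\ge0,\quad\text{with strict inequality if }w>m\text{ and }\sigma>0 .
\end{equation}

Next we show that the direction of $\bb_{\tau,m}$ tends uniformly to $\boldsymbol\ell$ on $\{w>m\}$ as $\tau\to\infty$. Take a smooth function $p\ge0$ on $[q_\cri,q_\cav]$ that vanishes near $q_\cri$ and satisfies $p<\sqrt{M^2-1}$ on its support. We can choose it so that $\arctan p$ is uniformly close to $\arctan\sqrt{M^2-1}$. For large $\tau$,
\[
q\,\frac{dp}{dq}+M^2p\le\tau(M^2-1-p^2),
\]
because $(M^2-1-p^2)/M^2$ has a positive lower bound on the support of $p$. For $\beta=p/\varrho$, this says that $\beta'\le\tau(\kappa^2-\beta^2)$. Therefore
\[
(\partial_\sigma+\beta\partial_\vartheta)(H_\sigma-\beta H_\vartheta)=(\kappa^2-\beta^2)H_{\vartheta\vartheta}-\beta'H_\vartheta\ge0 .
\]
Since $H_\sigma-\beta H_\vartheta$ vanishes at $\sigma=0$, we obtain $\varrho H_\sigma\ge pH_\vartheta$. Together with \eqref{eq:drift}, this proves the claim.

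\step{5}{The entropies $\bc$ and $\bb$} Let $\bb'=\bv_H$, where $H$ has data $(0,-\chi(\vartheta-m_1))$ on the sonic line. Then $\bb'=0$ for $w\le m_1$, and $\bb'\wedge\boldsymbol\ell>0$ at the sonic states with $w\ge m_2$. By Step 4 and compactness, for small $\varepsilon>0$ the map $\bb''=\bb_{1,m_0}+\varepsilon\bb'$ satisfies
\[
\bb''\wedge\bd\ge0\quad\text{on }K_+,\qquad \bb''\wedge\boldsymbol\ell>0\quad\text{on }K_+\cap\{w\ge m_2\}.
\]
Set $\bc=(\vartheta-2,\varrho P)+A\bb''$, with $A$ so large that $\bc\wedge\boldsymbol\ell>0$ on $K_+\cap\{w\ge m_2\}$. Then $\bc\wedge\bd\ge\varrho P\ge\delta$. Finally, set $\bb=\bb_{\tau,m_2}$, with $\tau$ so large that $\bc\wedge\bb\ge\delta|\bb|$. Note that $\bb(\bu_2)\ne0$.

The remaining inequalities in \eqref{eq:quad} follow from the quadrants in which the vectors lie. Indeed, $\ba$ and $\bb$ lie in the closed first quadrant, $\bd$ lies in the open second quadrant, and so does $\bc$ on $\{w\le m_0\}$.
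\end{proof}

\section{Compensated Compactness and Subsonic Regularity}\label{sec:compact}

We first prove a version of Morawetz's compactness theorem that allows cavitation; compare \cite[\S\S6--7]{CGS} for the supersonic case.

\begin{prop}[Compactness]\label{prop:compact}
The class $\cE(D)$ is compact in $L^1_\loc(D)$.
\end{prop}

\begin{proof}
The measures $\mu$ are nonnegative divergences of uniformly bounded fields, so they are locally uniformly bounded. By \eqref{eq:dom} and Murat's lemma \cite{Mu}, each $\div\Q_H(\bu)$ lies in a compact subset of $H^{-1}_\loc$. By the div--curl lemma \cite{Tar}, the Young measure $\nu$ of a subsequence satisfies, at a.e.\ point,
\begin{equation}\label{eq:tartar}
\langle\nu,\Q\wedge\tilde\Q\rangle=\langle\nu,\Q\rangle\wedge\langle\nu,\tilde\Q\rangle .
\end{equation}
This holds for all entropy fields, and for their uniform limits on $R=\operatorname{supp}\nu$.

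Suppose that $R$ contains a subsonic state. Apply \eqref{eq:tartar} to the field $\Q_j$ of Proposition \ref{prop:peak} and its complex conjugate. Let $U$ be a neighborhood of $\zeta$ on which $\V$ varies by at most $\eta$, and let $I_j=\int_U|g_j|^2d\nu$. By properties (ii) and (iii), the contribution of $R\setminus U$ is negligible compared with $I_j$. Since $\V\wedge\overline\V\ne0$, we obtain
\[
I_j\le\Big|\int_Ug_j\,d\nu\Big|^2+(C\eta+o(1))I_j\le\big(\nu(U)+C\eta+o(1)\big)I_j .
\]
Shrinking $U$ gives $\nu=\delta_\zeta$.

Suppose instead that $R\subset K_+$ has more than one point. Let $\Q_\ba,\dots,\Q_\bd$ be the fields that correspond to the maps in Proposition \ref{prop:quad}. By \eqref{eq:wedge}, \eqref{eq:quad}, and \eqref{eq:tartar}, the averages of $\Q_\bc$ and $\Q_\bd$ form a basis. In this basis, the average of $\Q_\bb$ lies in the open first quadrant, and that of $\Q_\ba$ lies in the open fourth quadrant. But their wedge product is zero, which is a contradiction.

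Thus $\nu$ is a Dirac mass, and the subsequence converges strongly. The conditions of Definition \ref{def:sol} pass to the limit.
\end{proof}

\begin{prop}[$\varepsilon$-Regularity]\label{prop:eps}
Let $\bu_0\in K$ be subsonic. There are $\varepsilon_0,\alpha,C>0$ with the following property. If $\bu\in\cE(B_r)$ and $\fint_{B_r}|\bu-\bu_0|^2\le\varepsilon_0^2$, then $B_{r/2}\subset\cS$ and $[\bu]_{C^\alpha(B_{r/2})}\le Cr^{-\alpha}$.
\end{prop}

\begin{proof}
Let $U'$ be a closed disc centered at $\bu_0$, consisting of subsonic states and contained in the interior of the set $U$ of Proposition \ref{prop:coercive}. We claim that there are $r_0\in(0,\frac18)$ and $\varepsilon_1>0$ such that, for $\bu\in\cE(B_1)$ and $\bar\bu\in U'$,
\begin{equation}\label{eq:decay}
\varepsilon^2:=\fint_{B_1}|\bu-\bar\bu|^2\le\varepsilon_1^2\quad\Longrightarrow\quad
\inf_{\bar\bu'}\fint_{B_{r_0}}|\bu-\bar\bu'|^2\le\frac{\varepsilon^2}4 .
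\end{equation}
Iteration of \eqref{eq:decay} and Campanato's criterion give the H\"older estimate, and show that $\bu$ stays in $U'$ on $B_{r/2}$. Then $\varphi$ is a $C^{1,\alpha}$ solution of an analytic elliptic equation, so it is analytic. It remains to prove \eqref{eq:decay}.

Take sequences $\bu_j$ and $\bar\bu_j\to\bar\bu$ with $0<\varepsilon_j\to0$. We may assume that $(\bu_j-\bar\bu_j)/\varepsilon_j\rightharpoonup\mathbf h$ in $L^2(B_1)$. For any entropy field $\Q$,
\[
\mathbf W_j:=\frac{\Q(\bu_j)-\Q(\bar\bu_j)}{\varepsilon_j}\rightharpoonup D\Q(\bar\bu)\mathbf h\qquad\text{in }L^2,
\]
since the Taylor remainder is $O(\varepsilon_j)$ in $L^1$. In particular, $\mathbf h$ solves the linearization of \eqref{eq:sys} at $\bar\bu$. This system is elliptic with constant coefficients, so $|\mathbf h(\x)-\mathbf h(0)|\le C|\x|$ on $B_{1/2}$.

By \eqref{eq:dQ}, the field
\[
\Q_*(\bu_j)-\Q_*(\bar\bu_j)-N(\bar\bu_j)\big(\varrho(\bu_j)\bu_j-\varrho(\bar\bu_j)\bar\bu_j\big)-\vartheta(\bar\bu_j)(\bu_j-\bar\bu_j)^\perp
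\]
is $O(|\bu_j-\bar\bu_j|^2)$. Its divergence is $\mu_j$, so $\mu_j(B_{3/4})\le C\varepsilon_j^2$. By \eqref{eq:dom}, $\div\mathbf W_j$ is $O(\varepsilon_j)$ in $W^{-1,3/2}(B_{3/4})$. Since $\bu_j$ is bounded, $\|\mathbf W_j\|_{L^4}\le C\varepsilon_j^{-1/2}$. Interpolation between $W^{-1,3/2}$ and $W^{-1,4}$ gives
\[
\|\div\mathbf W_j\|_{H^{-1}(B_{3/4})}\le C\varepsilon_j^{3/5}\varepsilon_j^{-1/5}\to0 .
\]

The div--curl lemma therefore applies. Put $\bar\bu_j'=\bar\bu_j+\varepsilon_j\mathbf h(0)$. Then $\varepsilon_j^{-2}\Delta(\bu_j,\bar\bu_j')$ converges in distributions to a quadratic form in $\mathbf h-\mathbf h(0)$. Test with a cutoff function between $B_{r_0}$ and $B_{2r_0}$, and use Proposition \ref{prop:coercive}:
\[
\limsup_{j\to\infty}\varepsilon_j^{-2}\fint_{B_{r_0}}|\bu_j-\bar\bu_j'|^2\le Cr_0^2 .
\]
The constant does not depend on $r_0$ or on the sequence. Choosing $Cr_0^2<\frac14$ proves \eqref{eq:decay} by contradiction.
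\end{proof}

We record a consequence of Proposition \ref{prop:eps} that will be used repeatedly:
\begin{equation}\label{eq:stable}
\text{if }\bu_j\to\bu\text{ in }\cE(B_1)\text{ and }0\in\cS(\bu),\text{ then }0\in\cS(\bu_j)\text{ for large }j .
\end{equation}

\section{Liouville Theorems and the Structure of Entropy Solutions}\label{sec:liouville}

The class $\cE$ is invariant under translations and dilations of $\x$. Throughout this section, $\Pi$ denotes the plane or an open half-plane with inner normal $\n$.

\begin{lemma}[Rescaling at a Peak]\label{lem:rescale}
Let $\bu\in\cE(\Pi)$ be nonconstant, with range $R$, and let $\zeta\in\partial R$ be subsonic. Then there are discs $B_{r_j}(\x_j)\subset\Pi$ such that $\bu(\x_j+r_j\,\cdot)$ converges to a solution $\tilde\bu$ that equals $\zeta$ on $B_{1/2}$. Moreover, either $\tilde\bu$ is nonconstant on $B_1$, or $\Pi$ is a half-plane and $r_j=\dist(\x_j,\partial\Pi)$.
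\end{lemma}

\begin{proof}
Take Lebesgue points $\x_j$ with $\bu(\x_j)\to\zeta$. Let $r_j\le\dist(\x_j,\partial\Pi)$ be maximal such that $\fint_{B_r(\x_j)}|\bu-\zeta|^2\le\varepsilon_0^2$ for all $r<r_j$. If $r_j=\infty$, then Proposition \ref{prop:eps} shows that $\bu$ is constant. So $r_j$ is finite.

By Propositions \ref{prop:compact} and \ref{prop:eps}, a subsequence of the rescalings converges to a solution $\tilde\bu$ that is analytic and subsonic on $B_{1/2}$, with $\tilde\bu(0)=\zeta$. The gradient of a solution of a planar elliptic equation without lower-order terms is quasiregular up to a reflection, hence open or constant \cite{AIM}. Since $\tilde\bu$ takes values in $R$ and $\zeta\in\partial R$, it is constant on $B_{1/2}$. If $r_j<\dist(\x_j,\partial\Pi)$ along the subsequence, then $\fint_{B_1}|\tilde\bu-\zeta|^2=\varepsilon_0^2$.
\end{proof}

\begin{theorem}[Liouville Theorem]\label{thm:liouville}
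Let $\bu\in\cE(\Pi)$ have $\mu=0$. If $\Pi$ is a half-plane, assume that each $\Q_H(\bu)$, $H\in\cG$, has a constant normal trace on $\partial\Pi$. Then $\bu$ is constant.
\end{theorem}

\begin{proof}
Suppose that $\bu$ is not constant, and let $R$ be its range. The proof has three steps.

\step{1}{Subsonic values} Suppose that $R$ contains a subsonic state, and take $\zeta$ and $\Q_j$ from Proposition \ref{prop:peak}. For any solution with $\mu=0$ and range in $R$, we may pass to the limit in $\div\Q_j=0$. This shows that the indicator function of the set where the solution equals $\zeta$ is locally constant.

The first alternative in Lemma \ref{lem:rescale} is therefore impossible. In the second alternative, $\tilde\bu\equiv\zeta$ on a half-plane, and $\tilde\bu$ has the same normal traces as $\bu$. So the trace of $\Q_j(\bu)$ is $\Q_j(\zeta)\cdot\n$. In the limit, $\mathbf 1_{\{\bu=\zeta\}}\V(\zeta)$ has the nonzero trace $\V(\zeta)\cdot\n$. Hence $\bu\equiv\zeta$, a contradiction. We conclude that $R\subset K_+$.

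\step{2}{Entropy coordinates} Take $\ba,\bb,\bc,\bd$ from Proposition \ref{prop:quad}, reflecting the flow if necessary. The corresponding fields are divergence-free, and have constant normal traces. Their stream functions $Z_\ba,\dots,Z_\bd$, as well as $\varphi$, are Lipschitz on $\overline\Pi$ and affine on $\partial\Pi$.

Consider a Lipschitz function that is affine on the boundary, and whose derivative in one coordinate has a fixed sign and is bounded away from zero. Replacing that coordinate by the function defines a bi-Lipschitz map of a plane or half-plane onto another, and this map is affine on the boundary. Taking the $x_1$-axis along $\e$, we apply this observation three times:
\[
(x_1,x_2)\mapsto(\varphi,x_2)\mapsto(\varphi,Z_\bd)\mapsto(Z_\bc,Z_\bd).
\]
The three steps use $\bu\cdot\e\ge q_*$, $d_2\ge\delta$, and $\bc\wedge\bd\ge\delta$, respectively. Let $\Pi'$ be the image of $\Pi$.

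In the new coordinates, $f=Z_\bb$ and $g=Z_\ba$ are nonconstant Lipschitz functions, affine on $\partial\Pi'$, with
\[
\nabla f=\frac{(\bb\wedge\bd,\ \bc\wedge\bb)}{\bc\wedge\bd},\qquad
\nabla g=\frac{(\ba\wedge\bd,\ -\ba\wedge\bc)}{\bc\wedge\bd}.
\]
By \eqref{eq:quad}, these gradients lie in closed cones inside the open first and fourth quadrants, respectively, apart from the origin. Also $\nabla f\wedge\nabla g=0$ a.e. By the area formula, the image of $(f,g)$ is a null set.

\step{3}{Crossing of level curves} The function $f$ is nondecreasing along a closed convex cone $\mathcal C$ that is wider on both sides than the first quadrant. Let $s$ be interior to the range of $f$. If $f$ is constant on $\partial\Pi'$, assume that $s$ differs from that constant.

The set $\{f<s\}-\mathcal C$ meets $\Pi'$ exactly in $\{f<s\}$. Its boundary is a complete Lipschitz graph, whose chords stay in closed cones inside the open second and fourth quadrants. Let $\Gamma_s$ be a component of this graph in $\Pi'$. Then $f=s$ on $\Gamma_s$. Since $f$ is affine on $\partial\Pi'$, the curve $\Gamma_s$ has at most one endpoint. It has none if $\Pi'=\R^2$ or if $f$ is constant on $\partial\Pi'$.

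The function $g$ is nondecreasing along the closed fourth quadrant. Hence it tends to $\sup g$ along an infinite end of $\Gamma_s$ in that quadrant, and to $\inf g$ along an infinite end in the opposite quadrant. Thus $g$ is nonconstant on $\Gamma_s$ if this curve has no endpoint. The same is true if $g$ is nonconstant on $\partial\Pi'$, for then $\sup g=-\inf g=\infty$. In these cases, Fubini's theorem shows that the image of $(f,g)$ has positive measure.

In the remaining case, $g$ is constant on $\partial\Pi'$, and the same argument applies with $f$ and $g$ exchanged. This contradicts Step 2.
\end{proof}

A \emph{blow-up} of $\bu$ at $\x$ is an $L^1_\loc$ limit of $\bu(\x+r_j\,\cdot)$ with $r_j\to0$. By Proposition \ref{prop:compact}, every sequence of radii has a subsequence that yields a blow-up, and blow-ups belong to $\cE(\R^2)$. At a point $\x\notin\cJ$, all blow-ups have $\mu=0$. They are therefore constant.

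Following \cite{DOW1}, we call an entire solution \emph{split} if there is a linear functional $L$ such that
\[
\div\Q_H(\bu)=L(\Q_H)\,\mu\qquad\text{for all }H\in\cG .
\]
If $\mu\ne0$, testing with one fixed function gives
\begin{equation}\label{eq:Lbound}
|L(\Q)|\le C\sup_R|\Q|,
\end{equation}
where $R$ is the range of the solution.

For $\cH$-a.e.\ $\x\in\cJ$, all blow-ups at $\x$ are split, with one and the same $L$. We call these points \emph{good}. To see this, take a countable family of entropy fields that is linear over $\mathbb Q$ and dense in the norm of $C(K)$. By \eqref{eq:dom}, their divergences have densities with respect to $\mu$. Let $\x\in\cJ$ be a $\mu$-Lebesgue point of all these densities, and let $L$ be given by their values at $\x$. Then the splitting identity holds for this family in every blow-up. Some blow-up at $\x$ has $\mu\ne0$. So $L$ is bounded by \eqref{eq:Lbound}, and the identity extends by density.

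\begin{prop}[Split Solutions with Subsonic Values]\label{prop:split}
A nonconstant split solution whose range contains a subsonic state is a planar jump.
\end{prop}

\begin{proof}
By Theorem \ref{thm:liouville}, $\mu\ne0$. Take $\zeta$ and $\Q_j$ from Proposition \ref{prop:peak}. By \eqref{eq:Lbound}, we may assume that $L(\Q_j)$ converges. Passing to the limit and separating real and imaginary parts, we find a constant vector $\mathbf m$ with
\begin{equation}\label{eq:indicator}
\nabla\mathbf 1_{\{\bu=\zeta\}}=\mathbf m\,\mu .
\end{equation}
The solution $\tilde\bu$ of Lemma \ref{lem:rescale} is split with the same $L$, and its range is contained in that of $\bu$. It therefore satisfies \eqref{eq:indicator} with the same $\mathbf m$. Since $\mathbf 1_{\{\tilde\bu=\zeta\}}$ is not constant, $\mathbf m\ne0$.

It follows that $\mathbf 1_{\{\bu=\zeta\}}$ is a nonconstant monotone function of $\mathbf m\cdot\x$. So $\{\bu=\zeta\}$ is a half-plane, and $\mu$ is a multiple of the length measure on its boundary. In the complementary half-plane, $\mu=0$ and all normal traces are constant. By Theorem \ref{thm:liouville}, $\bu$ is constant there.
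\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Part (i) follows from Proposition \ref{prop:eps}. Part (iii) holds because blow-ups outside $\cJ$ are constant. We prove the other two parts in three steps.

\step{1}{Strong traces} Since $\mu\ge0$ and $\Q_*(\bu)$ is bounded, $\mu$ is locally finite up to $\partial D'$. By \eqref{eq:dom} and \cite{CF}, each $\Q_H(\bu)$ has a bounded normal trace on $\partial D'$. At $\cH$-a.e.\ $\x\in\partial D'$, the boundary has a tangent, $\mu(B_r(\x)\cap D')=o(r)$, and $\x$ is a Lebesgue point of the traces for a countable dense family of entropy fields.

Every blow-up from within $D'$ at such a point satisfies the hypotheses of Theorem \ref{thm:liouville} in a half-plane, so it is constant. By Lemma \ref{lem:jump}, the constant is determined by the normal traces at $\x$. This proves (iv).

\step{2}{Blow-ups with subsonic values} Let $\x\notin\cS$, and suppose that $\x$ is good or lies outside $\cJ$. If all blow-ups at $\x$ have range in $K_+$, then the limit in (ii) holds. Let $\Sigma$ be the set of the remaining points.

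At $\x\in\Sigma$, some blow-up has subsonic values. It is not constant, by \eqref{eq:stable}. Hence $\x$ is good, and the blow-up is a planar jump by Proposition \ref{prop:split}. Lemma \ref{lem:jump} shows that its states $\bu^\pm$ and normal $\n$ are as described in (ii). Moreover,
\[
L(\Q)=\alpha\,\big(\Q(\bu^+)-\Q(\bu^-)\big)\cdot\n\qquad\text{for some }\alpha>0 .
\]

Consider any other nonconstant blow-up at $\x$, with range $R$. If $R\subset K_+$, the peak entropies for $R\cup\{\bu^\pm\}$ tend to zero uniformly on $R$, while $L(\Q_j)\to\alpha\V(\bu^+)\cdot\n\ne0$. This contradicts \eqref{eq:Lbound}. So this blow-up is also a planar jump with a subsonic state.

Now apply Proposition \ref{prop:peak} to the set formed by the states of both jumps, and evaluate $\lim L(\Q_j)$ in both representations. This shows that the two jumps have the same subsonic state and the same vector $\alpha\n$. By Lemma \ref{lem:jump}, they also have the same supersonic state. Thus every blow-up at $\x$ is either constant or a translate of a single jump $\bu^0$ centered at the origin.

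\step{3}{Centering} Let $h(r)=\|\bu(\x+r\,\cdot)-\bu^0\|_{L^1(B_1)}$. Dilations of blow-ups are blow-ups, so $\liminf_{r\to0}h(r)=0$. Let $\eta>0$ be small. A blow-up within distance $\eta$ of $\bu^0$ is a small translate of $\bu^0$, and doubling the scale halves the translation. By compactness, there is $r_\eta>0$ such that
\[
r<r_\eta\ \text{ and }\ h(r)\le\eta\quad\Longrightarrow\quad h(2r)\le\eta\ \text{ and }\ \sup_{[r,2r]}h\le2\eta .
\]
We may start this iteration from arbitrarily small radii. Hence $h\le2\eta$ on $(0,r_\eta)$, and so $h(r)\to0$.

Thus every point of $\Sigma$ is an approximate jump point of $\bu$. The set of approximate jump points of any locally integrable function on a planar domain is countably rectifiable \cite{DN}. This proves (ii).
\end{proof}

\section{The Minimum Principle}\label{sec:min}

\begin{proof}[Proof of Theorem \ref{thm:min}]
Let $\Xi$ be the set of subsonic vectors $\xi$ for which some $\bu=\nabla\varphi\in\cE(\R^2)$ satisfies
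\begin{equation}\label{eq:touch}
\varphi(\x)\ge\xi\cdot\x\quad\text{on }\R^2,\qquad \varphi(0)=0,\qquad 0\notin\cS(\bu).
\end{equation}
By blow-up and \eqref{eq:stable}, any counterexample to the theorem gives $\nabla\Phi(\x)\in\Xi$. It therefore suffices to show that $\Xi$ is empty.

Suppose that it is not. By Proposition \ref{prop:compact} and \eqref{eq:stable}, $\Xi$ is relatively closed in the subsonic disc. Evaluating \eqref{eq:touch} along $-\e$ shows that $\xi\cdot\e\ge q_*$ on $\Xi$. So we can choose $\xi\in\Xi$ of minimal length, and $\xi\ne0$. Take $\bu$ as in \eqref{eq:touch}, and put
\[
f=\varphi-\xi\cdot\x,\qquad Z=\{f=0\}.
\]
The rest of the proof has three steps.

\step{1}{The contact set has a boundary of positive length} In $\cS$, the function $f$ solves a linear elliptic equation with no lower-order terms. By the strong maximum principle, $Z\cap\cS$ is open. Conversely, interior points of $Z$ belong to $\cS$. Hence $\partial Z=Z\setminus\cS$, and this set contains $0$.

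Suppose that $\cH(\partial Z)=0$. Then $\R^2\setminus\partial Z$ is connected, so $Z$ has empty interior. Thus $Z=\partial Z$, and some circle $\partial B_r$ misses $Z$. For $\xi'=(1-\varepsilon)\xi$ with small $\varepsilon>0$, the minimizers of $\varphi-\xi'\cdot\x$ on $\overline{B_r}$ form a compact subset of $B_r$. By the strong maximum principle, a boundary point of this subset is not in $\cS$. Blowing up at that point gives $\xi'\in\Xi$, contrary to the choice of $\xi$. Hence $\cH(\partial Z)>0$.

\step{2}{Reduction to a split solution} Every blow-up at a point of $\partial Z$ satisfies \eqref{eq:touch}. It cannot be constant, since the constant would have to be $\xi$, which is subsonic. Hence $\partial Z\subset\cJ$. By Step 1, $\partial Z$ contains a good point. Replacing $\bu$ by a blow-up at that point, we may assume that $\bu$ is split and nonconstant.

If the range of $\bu$ contains a subsonic state, then $\bu$ is a planar jump by Proposition \ref{prop:split}. Its potential is concave and not affine, so it cannot lie above $\xi\cdot\x$. Therefore $q\ge q_\cri$ a.e.

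\step{3}{Exclusion of supersonic values} Use the test function
\[
\psi=\exp\big(-f-\varepsilon\langle\x\rangle\big),\qquad \langle\x\rangle=(1+|\x|^2)^{1/2},
\]
which decays exponentially because $f\ge0$. Conservation of mass gives
\[
0=\int\psi\,\varrho\,\bu\cdot\big(\bu-\xi+\varepsilon\nabla\langle\x\rangle\big)\ge\int\psi\,\varrho\,q\,\big(q_\cri-|\xi|-\varepsilon\big).
\]
For small $\varepsilon$, this forces $\varrho=0$ and $q=q_\cav$ a.e.

Let $\omega\in(-\pi,\pi)$ be the angle from $\xi$ to $\bu$; it differs from $\vartheta$ by a constant. At the vacuum, $\Q_*=\vartheta\bu^\perp-\bu$. Hence the field $\Q=\bu-\xi-\omega\bu^\perp$ satisfies $\div\Q=-\mu\le0$. Since $\omega\sin\omega\le2(1-\cos\omega)$,
\[
(\bu-\xi)\cdot\Q=|\bu-\xi|^2-q_\cav|\xi|\,\omega\sin\omega\ge(q_\cav-|\xi|)^2 .
\]
Testing with $\psi$ gives
\[
0\ge\int\psi\,\Q\cdot\big(\bu-\xi+\varepsilon\nabla\langle\x\rangle\big)\ge\big((q_\cav-|\xi|)^2-C\varepsilon\big)\int\psi .
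\]
This is impossible for small $\varepsilon$, and the proof is complete.
\end{proof}

\section{Uniqueness of Entropy Solutions}\label{sec:unique}

For $\Phi\in C^2$, let
\[
\cA\Phi=c^2\,\Delta\Phi-\nabla^2\Phi(\nabla\Phi,\nabla\Phi),\qquad c=c(|\nabla\Phi|).
\]
Smooth solutions of \eqref{eq:sys} satisfy $\cA\varphi=0$. Let $G$ be the union of a connected open set and a smooth, relatively open part of its boundary. We call a continuous function $\varphi$ a \emph{supersolution} on $G$ if $\varphi-\Phi$ has no local minimum, relative to $G$, at a point where
\begin{equation}\label{eq:test}
|\nabla\Phi|<q_\cri,\qquad \cA\Phi>0,\qquad\text{and}\quad \partial_\n\Phi>0\ \text{ if the point is on the boundary}.
\end{equation}
The conditions \eqref{eq:test} are open and invariant under $\Phi\mapsto r\Phi(\cdot/r)$, and a local minimum can be made strict by adding a quartic term. So the supersolution property passes to locally uniform limits of rescalings.

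\begin{lemma}\label{lem:super}
The local potentials of an entropy solution of the Morawetz problem are supersolutions on $\overline\Omega\setminus E$.
\end{lemma}

\begin{proof}
Suppose that $\varphi-\Phi$ has a local minimum at a point where \eqref{eq:test} holds. If the point is interior, then $\varphi$ is smooth near it by Theorem \ref{thm:min}. At that point $\nabla\varphi=\nabla\Phi$ and $\nabla^2\varphi\ge\nabla^2\Phi$. Ellipticity gives $0=\cA\varphi\ge\cA\Phi>0$, a contradiction.

Suppose that the point is on $\partial\Omega$. Choose coordinates centered there, with $\e=(1,0)$ and $\n=(0,1)$. Blow up to obtain a solution in $\{x_2>0\}$, and let $\tilde\varphi$ be the even extension of its potential. We claim that $\tilde\bu=\nabla\tilde\varphi$ is an entire entropy solution.

Let $\mu_\infty$ be the weak limit of the rescaled measures $\mu$ on the closed half-plane. For $H\in\cG$, put $\check H(\sigma,\vartheta)=H(\sigma,-\vartheta)$. For a test function $\psi$, put $\check\psi(x_1,x_2)=\psi(x_1,-x_2)$. Then
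\[
\int_{\R^2}\Q_H(\tilde\bu)\cdot\nabla\psi=\int_{\{x_2>0\}}\big(\Q_H(\tilde\bu)\cdot\nabla\psi+\Q_{\check H}(\tilde\bu)\cdot\nabla\check\psi\big).
\]
Apply the Gauss--Green formula to the right-hand side before passing to the blow-up limit. The strong trace of $\bu$ is tangent to the wall, so its angle tends uniformly to zero. The boundary terms therefore cancel in the limit, because $H_\vartheta+\check H_\vartheta=0$ at $\vartheta=0$.

It follows that $\tilde\bu$ solves \eqref{eq:sys}, and that $\div\Q_*(\tilde\bu)$ is the sum of $\mu_\infty$ and its reflection. It also follows that \eqref{eq:dom} holds with constants $C_H+C_{\check H}$. This proves the claim.

With $\nabla\Phi(0)=(\xi_1,\xi_2)$, we have $\xi_2>0$, $\tilde\varphi(0)=0$, and
\[
\tilde\varphi\ge\xi_1x_1+\xi_2|x_2|.
\]
Theorem \ref{thm:min}, applied with the test function $\xi_1x_1$, shows that $\tilde\varphi$ is differentiable at $0$. This is incompatible with the last inequality.
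\end{proof}

\begin{lemma}[Strong Minimum Principle]\label{lem:hopf}
Let $\varphi$ be a supersolution on $G$. Let $\bar\varphi$ be a smooth subsonic solution, with $\partial_\n\bar\varphi=0$ on the boundary part of $G$. If $\varphi-\bar\varphi$ attains its minimum over $G$, then it is constant.
\end{lemma}

\begin{proof}
Let the minimum of $f=\varphi-\bar\varphi$ be zero, and suppose that $f\not\equiv0$. Then there is a closed disc $\overline{B_r(\mathbf y)}\subset G$ on which $f$ vanishes at exactly one point $\x_0$, with $\x_0\in\partial B_r(\mathbf y)$. We may assume that the disc meets the boundary at most at $\x_0$.

Let $h=e^{-A|\x-\mathbf y|^2}-e^{-Ar^2}$ and $\Phi=\bar\varphi+\varepsilon h$. The linearization of $\cA$ at $\bar\varphi$ is elliptic. So, for large $A$ and small $\varepsilon$, the function $\Phi$ satisfies \eqref{eq:test} on the annulus $\frac r2\le|\x-\mathbf y|\le r$, and $f-\varepsilon h\ge0$ on the boundary of the annulus. By the supersolution property, $f-\varepsilon h\ge0$ in the annulus. The same holds outside the disc, where $h\le0$. Thus $\varphi-\Phi$ has a local minimum at $\x_0$, a contradiction.
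\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Since the circulations agree, $f=\varphi-\bar\varphi$ is a single-valued Lipschitz function on $\overline\Omega$. Suppose that it is not constant. The proof has four steps.

\step{1}{The minimum is attained} Outside a large disc, both velocities lie in a small subsonic disc around $\bu_\infty$. By elliptic regularity, both flows are smooth there. If the wall is unbounded, we reflect them evenly across its flat part. By the slip condition, both flows have zero net mass flux through large circles.

We use the asymptotic expansion of Finn--Gilbarg \cite{FG}. For a smooth flow near infinity with subsonic limit $\bu_\infty$ and zero net mass flux, the potential equals $\bu_\infty\cdot\x$, plus an angular term determined by $\bu_\infty$ and the circulation, plus a function with a finite limit. Hence $f$ is bounded.

Outside a disc, $f$ solves a linear uniformly elliptic equation in divergence form. In the plane, the point at infinity is removable for bounded solutions of such equations. So the infimum of $f$ over the exterior of a large circle is attained on that circle, and $f$ attains its minimum over $\overline\Omega$.

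By Lemmas \ref{lem:super} and \ref{lem:hopf}, all minimum points lie in the finite set $E$. Take one of them as the origin, and normalize $\varphi(0)=\bar\varphi(0)=0$. Let $\xi=\bar\bu(0)$. If $0\in\partial\Omega$, then $\xi$ is tangent to $\partial\Omega$.

\step{2}{The minimum is conical} Let $d=\dist(\cdot,\partial\Omega)$ if $0\in\partial\Omega$, and $d=0$ otherwise. For a small $r$ and all small $\varepsilon>0$, the function $\Phi=\bar\varphi+\varepsilon(|\x|+\frac12d)$ satisfies \eqref{eq:test} on $\overline\Omega\cap\overline{B_r}\setminus\{0\}$. Indeed, $\cA\Phi\ge\varepsilon(\delta/|\x|-C)$, and $\partial_\n\Phi\ge\varepsilon(\frac12-C|\x|)$ on the wall.

We may assume that $\overline{B_r}\cap E=\{0\}$. Then $f>0$ on $\overline\Omega\cap\partial B_r$, so $\varphi>\Phi$ there for small $\varepsilon$. The minimum of $\varphi-\Phi$ over $\overline\Omega\cap\overline{B_r}$ is therefore attained at $0$. Hence $f\ge\varepsilon|\x|$ near $0$.

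\step{3}{Decreasing the slope} Let $T$ be the set of $t\in[0,1]$ such that
\[
\liminf_{\x\to0}\frac{\varphi(\x)-t\,\xi\cdot\x}{|\x|}>0 .
\]
It is relatively open, and it contains $1$ by Step 2. We claim that $0\in T$.

Otherwise $\xi\ne0$, and there is $t\in[0,1)\setminus T$ with $(t,1]\subset T$. For this $t$, the lower limit equals zero. Rescale $\varphi$ along a sequence of points that realizes it. A subsequence converges locally uniformly to a supersolution $\varphi_\infty$ on the punctured plane or the punctured closed half-plane. It satisfies $\varphi_\infty\ge t\,\xi\cdot\x$, with equality at a point of the unit circle. Lemma \ref{lem:hopf} gives $\varphi_\infty\equiv t\,\xi\cdot\x$. But $1\in T$ implies $\varphi_\infty\ge\xi\cdot\x$, which fails at $\x=\xi$. This proves the claim.

\step{4}{Conservation of mass} By Step 3, $\varphi\ge\delta|\x|$ near $0$. For small $\eta>0$, the function $(\eta-\varphi)_+$, restricted to a neighborhood of $0$, is a compactly supported Lipschitz test function. The mass equation and the slip condition give
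\[
\int_{\{\varphi<\eta\}}\varrho\,|\bu|^2=0,
\]
where the integral is taken over that neighborhood. Since $\bu\ne0$ a.e., the density vanishes near $0$. This contradicts Definition \ref{def:bvp}(iii). Therefore $f$ is constant, and $\bu=\bar\bu$.
\end{proof}

\end{document}
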